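\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Periodic quasiconformal maps of $S^3$: the Smith conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An orientation preserving periodic diffeomorphism of $S^3$ with a fixed point is conjugate to a rotation. For homeomorphisms this is false. We prove it in the quasiconformal category: an orientation preserving periodic quasiconformal homeomorphism of $S^3$ with a fixed point is conjugate to a rotation by a quasiconformal homeomorphism. The dilatation of the conjugacy depends only on the period and the dilatation of the map. We also show that an orientation preserving periodic bi-Lipschitz homeomorphism of $\R^3$, other than the identity, is bi-Lipschitz conjugate to a rotation if and only if its fixed set is a chord-arc curve.
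\end{abstract}
\maketitle

\section{Introduction}

We study periodic homeomorphisms of $S^3=\R^3\cup\{\infty\}$ which preserve orientation and have a fixed point. The fixed set of such a map, other than the identity, is a Jordan curve \cite{Sm}. If the map is smooth, then the curve is unknotted and the map is conjugate to a rotation. This is the Smith conjecture, proved in \cite{MB}. For a homeomorphism the curve may be wild, as Montgomery and Zippin \cite{MZ} showed by modifying Bing's involution \cite{Bi}.

Quasiconformal maps lie between these two classes. Our question is whether a quasiconformal map of this kind is \emph{quasiconformally} conjugate to a rotation. It is a basic case of the conjugacy problem for quasiconformal groups (see \cite{Tu,GM}), and there are two ways in which the answer could be negative. The fixed curve could be wild. Or a topological conjugacy could exist without a quasiconformal one. The second phenomenon does occur if orientation is reversed. The product of a snowflake curve with a line is the fixed set of a bi-Lipschitz reflection of $\R^3$, but it is not a quasiconformal image of a plane \cite{Tu}.

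Heinonen and Yang \cite{HY} proved that the complement of the fixed curve of a periodic quasiconformal map is a uniform domain. Grillet \cite{Gr} proved that periodic maps with bi-Lipschitz constants close to $1$ are topologically conjugate to smooth ones. Freedman and Starbird \cite{FS} showed that Bing's involution has no quasiconformal conjugate, and tameness of quasiconformal reflections was announced in \cite{Ha}.

Theorem \ref{main} below gives a positive answer, with no restriction on the dilatation or the period. Let $g$ be an orientation preserving periodic quasiconformal homeomorphism of $S^3$ with a fixed point. We construct a homeomorphism $F$ of $S^3$ such that:\newline
1. The map $F^{-1}gF$ is a rotation;\newline
2. The map $F$ is quasiconformal;\newline
3. The dilatation of $F$ depends only on the period and the dilatation of $g$.

The bi-Lipschitz version (Theorem \ref{lip} below) says that the only obstruction to a bi-Lipschitz conjugacy is the metric of the fixed curve.

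Besides the classical topology of $3$-manifolds \cite{He}, we use the following four results.

\begin{theorem}[\cite{Sm,Ne,MB}]\label{smith}
Let $g\ne\mathrm{id}$ be an orientation preserving periodic homeomorphism of $S^3$. Its fixed set is empty or a Jordan curve, and the diameter of some orbit exceeds a universal positive constant. If $g$ is smooth, then the fixed curve is unknotted.
\end{theorem}

\begin{theorem}[{\cite{Su}, \cite[Section 3]{TV2}}]\label{sullivan}
Let $U\subset\R^3$ be open, $B\subset U$ compact, and $\epsilon>0$. There are $\delta>0$ and a function $K\mapsto K'$ with the following property. Every $K$-quasiconformal embedding $U\to\R^3$ which is $\delta$-close to the identity agrees on $B$ with a $K'$-quasiconformal homeomorphism of $\R^3$ which is $\epsilon$-close to the identity. The same holds for locally $K$-bi-Lipschitz embeddings and $K'$-bi-Lipschitz homeomorphisms.
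\end{theorem}

\begin{theorem}[\cite{Mo,Mu,Pa}]\label{pardon}
$1)$ An embedding of an open subset of $\R^3$ into $\R^3$ which is a diffeomorphism near a closed set $Z$ is a uniform limit of smooth embeddings that agree with it near $Z$.\newline
$2)$ A continuous action of a finite group on $S^3$ which is smooth near a closed invariant set $Z$ is a uniform limit of smooth actions that agree with it near $Z$.
\end{theorem}

\begin{theorem}[\cite{MY1,MY2}]\label{my}
Let $V$ be a compact orientable $3$-manifold.\newline
$1)$ Give $V$ a Riemannian metric which is a product near $\partial V$. A smooth simple closed curve in $\partial V$ which is contractible in $V$ bounds a disk of least area, and each such disk is properly embedded. Two such disks with disjoint boundaries are disjoint. Two distinct such disks with the same boundary meet only along it.\newline
$2)$ Let a finite group act smoothly on $V$ preserving orientation, and let $S$ be an invariant union of components of $\partial V$. There is an invariant family of disjoint disks whose boundaries lie in $S$ and normally generate the kernel of $\pi_1(S')\to\pi_1(V)$ for each component $S'$ of $S$.
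\end{theorem}

In Section \ref{line} we show that the fixed curve is a quasicircle, and we conjugate $g$ to a map which is smooth, with scale invariant bounds, away from this curve. In Section \ref{group} we prove that the complement of the curve has infinite cyclic fundamental group. The main step is a minimax argument for least area disks, in the spirit of extremal length. The result applies to all limits of rescalings of $g$, so no knot appears at any scale. In Section \ref{conjugacy} we use this to identify the quotient of the complement with the product of the hyperbolic plane and a circle, by a bi-Lipschitz map. The lift of this map gives the conjugacy.

\section{Definitions and Notations}

We place a fixed point at infinity and work in $\R^3$.

\begin{definition}\label{admissible}
Fix $K\ge1$ and an integer $m\ge2$. An \emph{admissible group} is a cyclic group $G$ of order $m$ consisting of orientation preserving $K$-quasiconformal homeomorphisms of $\R^3$. By Theorem \ref{smith}, each nontrivial element fixes a Jordan curve in $S^3$. All these curves contain the fixed curve of a generator, so they coincide. We denote this curve by $\Gamma\cup\{\infty\}$ and call $\Gamma$ the \emph{fixed line}. The group acts freely on $M=\R^3\setminus\Gamma$.

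We put $d(x)=\dist(x,\Gamma)$. The \emph{quasihyperbolic metric} of $M$ is $|dx|/d(x)$. By Alexander duality, $M$ has the homology of a circle, and the linking number with $\Gamma\cup\{\infty\}$ is a $G$-invariant isomorphism $\lk:H_1(M)\to\Z$.
\end{definition}

\begin{definition}
Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f$ is \emph{$\eta$-quasisymmetric} if $|x-y|\le t|x-z|$ implies $|f(x)-f(y)|\le\eta(t)|f(x)-f(z)|$. A \emph{chord-arc curve} is a bi-Lipschitz image of $\R$.
\end{definition}

\begin{remark}\label{compact}
A $K$-quasiconformal homeomorphism of $\R^3$ is quasisymmetric, with $\eta$ depending on $K$. Those which fix the origin and a unit vector form a compact family. The $\eta$-quasisymmetric maps $f:\R\to\R^3$ with $f(0)=0$ and $|f(1)|=1$ form a compact, uniformly proper family. See \cite{Va,TV1}.
\end{remark}

\begin{definition}\label{scales}
Let $\HH=\{(s,t):t>0\}$ be the hyperbolic plane, and let $Y^R$ be the open $R$-neighborhood of a set $Y\subset\HH$. Suppose that $\Gamma=f(\R)$, where $f$ is $\eta$-quasisymmetric. For $z=(s,t)\in\HH$ and $a>1$ put
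$$\rho(z)=|f(s+t)-f(s)|,\qquad A(z,a)=\{x:|x-f(s)|<a\rho(z),\ d(x)>\rho(z)/a\}.$$
Let $S_z(x)=(x-f(s))/\rho(z)$. The \emph{rescaling at $z$} consists of the map $f_z(u)=S_zf(s+tu)$ and the group $G_z=S_zGS_z^{-1}$. For $x\in M$ choose $z(x)=(s,t)$ so that $f(s)$ is a point of $\Gamma$ nearest to $x$ and $\rho(s,t)=d(x)$.
\end{definition}

\begin{remark}\label{compare}
If $x\in A(z,a)$, then the distance from $z(x)$ to $z$ is bounded in terms of $a$ and $\eta$. Conversely, if this distance is at most $R$, then $x\in A(z,a)$ with $a$ depending on $R$ and $\eta$. To see this, rescale so that $z=(0,1)$ and apply Remark \ref{compact}.
\end{remark}

Outside Section \ref{group}, the words ``bounded'' and ``uniform'' refer to constants depending only on $K$, $m$ and the parameters under discussion.

\section{The Fixed Line}\label{line}

\begin{lemma}\label{quasiline}
The fixed line of an admissible group is the image of an $\eta$-quasisymmetric map $f:\R\to\R^3$, where $\eta$ depends only on $K$.
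\end{lemma}

\begin{proof}
Let $g\in G$ have prime order $q$. For a path $\beta$ in $M$ from $x$ to $gx$, let $\hat\beta$ be the loop $\beta\cdot g\beta\cdots g^{q-1}\beta$. The residue $\kappa=\lk(\hat\beta)\bmod q$ does not depend on $x$ or $\beta$.

We claim that $\kappa\ne0$. The quotient of $\pi_1(M/\langle g\rangle)$ by the kernel of $\lk\bmod q$ is a central extension of $\Z_q$ by $\Z_q$, in which the $q$-th power of the class of $\beta$ is $\kappa$. If $\kappa=0$, the extension splits, and $\lk\bmod q$ comes from a cohomology class on $M/\langle g\rangle$. Then the Cartan--Leray spectral sequence with coefficients in $\Z_q$ degenerates, and the $3$-manifold $M/\langle g\rangle$ has nonzero cohomology in all degrees. This is impossible.

Let $a,b\in\Gamma$, and rescale so that $|a-b|=1$. By Remark \ref{compact}, there are concentric open balls $B_1=B(a,2)\subset B_2\subset B_3\subset B_4$, with radii depending only on $K$, such that $GB_i\subset B_{i+1}$. Let $I$ be the component of $\Gamma\cap B_4$ containing $a$. Close it to a Jordan curve $J$ by an arc outside $B_4$. For $h\in G$, the curves $J$ and $hJ$ coincide in $B_3$. Hence, for a loop $\gamma$ in $B_2\setminus\Gamma$,
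$$\lk(h\gamma,J)=\lk(h\gamma,hJ)=\lk(\gamma,J).$$
It follows that, for $x$ in the connected set $B_1\setminus\Gamma$ and $\beta\subset B_2\setminus\Gamma$, the residue $\lk(\hat\beta,J)\bmod q$ does not depend on $x$ or $\beta$. If $\beta$ is close to $a$, the residue is $\kappa$. If $b\notin I$ and $\beta$ is close to $b$, it is $0$. Thus $b\in I$.

We have shown that the diameter of a subarc of $\Gamma$ is at most a constant times the distance between its ends. By \cite[Theorem 4.9]{TV1}, compact subarcs of $\Gamma$ have uniformly quasisymmetric parametrizations. Normalize these at two points and pass to a limit.
\end{proof}

From now on we fix such a map $f$.

\begin{lemma}\label{limits}
$1)$ Any sequence of rescalings, of the same or of different admissible groups, has a subsequence converging to a pair $(f_\infty,G_\infty)$, where $G_\infty$ is admissible with the fixed line $f_\infty(\R)$.\newline
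$2)$ For $h\in G\setminus\{1\}$ and $x\in M$, both $|hx-x|$ and $d(hx)$ are uniformly comparable to $d(x)$.\newline
$3)$ For every $a$ there is $b$ such that any two points of $A(z,a)$ are joined in $A(z,b)$ by a path of length at most $b\rho(z)$, and $A(z,b)$ contains a loop with linking number $1$.
\end{lemma}

\begin{proof}
$1)$ A limit exists by Remark \ref{compact}. By Theorem \ref{smith}, nontrivial elements cannot converge to the identity, so $G_\infty$ is admissible. Its fixed line contains the properly embedded line $f_\infty(\R)$, hence equals it.

$2)$ In the rescaling at $z(x)$, the point $x$ becomes a unit vector at distance $1$ from the fixed line. Now use $1)$ and the fact that $G_\infty$ acts freely on the complement of its fixed line.

$3)$ Suppose that the statement fails with $b=k$ for the $k$-th term of a sequence of rescalings, and pass to a limit. For large $k$, the rescaled sets $A(z,a)$ lie in one compact connected polyhedron $P\subset\R^3\setminus f_\infty(\R)$. We may assume that $P$ contains a loop with linking number $1$. The fixed curves converge uniformly as maps to $S^3$, so this loop also links them once for large $k$. Since $P$ lies in the rescaled sets $A(z,b)$ for a fixed $b$ and all large $k$, we have a contradiction.
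\end{proof}

In particular, the elements of $G$ move points a bounded quasihyperbolic distance. In the next lemma, $B(r)$ is the open ball of radius $r$ about the origin, and \emph{bounds} for a smooth map $h$ are upper bounds for $|(Dh)^{-1}|$ and for each $|D^kh|$, $k\ge1$.

\begin{lemma}\label{local}
Let $r,\epsilon>0$, and let $h$ range over a compact family of $K$-quasiconformal homeomorphisms of $\R^3$. Suppose that $h$ is smooth, with given bounds, on the part in $B(4)$ of the $r$-neighborhood of a closed set $P$. Then there is a uniformly quasiconformal homeomorphism $\varphi$ of $\R^3$ such that:\newline
$1)$ It is $\epsilon$-close to the identity, and is the identity on $P$ and outside $B(2)$;\newline
$2)$ The map $h\varphi$ is smooth on $B(1)$, with uniform bounds.
\end{lemma}

\begin{proof}
Replace $P$ by the union of the cubes of a fixed fine grid which meet $P\cap\overline{B(2)}$. There are finitely many such unions, so we may fix $P$. Fix also neighborhoods $P\subset U_1\Subset U_2\Subset U_3\subset B(3)$ on which the bounds hold. The maps $h$ form a compact family in the topology which adds $C^\infty$ convergence on compact subsets of $U_3$.

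Let $h_0$ be one of them. By Theorem \ref{pardon}, there is a smooth embedding $k_0$ of $B(4)$, as close to $h_0$ as we wish, equal to $h_0$ on $U_2$. Let $\chi$ be a smooth function supported in $U_2$ and equal to $1$ on $U_1$. For $h$ near $h_0$, the map $k=k_0+\chi\cdot(h-h_0)$ is a smooth embedding of $\overline{B(3)}$ equal to $h$ on $U_1$. By compactness, for any $\delta>0$ we obtain for every $h$ an embedding $k$, with uniform bounds depending on $\delta$, such that $\psi=h^{-1}k$ is $\delta$-close to the identity. The map $\psi$ is uniformly quasiconformal and is the identity on $U_1$.

Let $\psi'=\psi$ on $B(3/2)$, and let $\psi'$ be the identity on $U_1$ and on $\{7/4<|x|<9/4\}$. For small $\delta$, this is an embedding of a fixed neighborhood of $\overline{B(1)}\cup P\cup\partial B(2)$. Apply Theorem \ref{sullivan} to this compact set, noting that its $\delta$ does not depend on the dilatation. Redefine the resulting homeomorphism to be the identity outside $B(2)$.
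\end{proof}

\begin{proposition}\label{normal}
After conjugation by a uniformly quasiconformal homeomorphism fixing $\Gamma$ pointwise, all $h\in G$ are smooth on $M$, and there are uniform constants $C_k$ such that
\begin{equation}\label{bounds}
|(Dh(x))^{-1}|\le C_1,\qquad |D^kh(x)|\le C_k\,d(x)^{1-k}\quad(k\ge1).
\end{equation}
\end{proposition}

\begin{proof}
Choose a Whitney cover of $M$ by balls $B_j=B(x_j,\sigma d(x_j))$ of bounded overlap, such that the balls $\frac12B_j$ still cover $M$. By Lemma \ref{limits}, for a small uniform $\sigma$ the indices fall into a bounded number of classes with the following property: the sets $h(5B_j)$, for $h\in G$ and $j$ in one class, are pairwise disjoint. We treat the classes one at a time. Each conjugation will be so close to the identity in the quasihyperbolic metric that the sets $h(4B_j)$ remain disjoint for the current action.

Let $Z$ be the union of the balls $\frac12B_j$ already treated. Suppose that all $h\in G$ are smooth and satisfy estimates of the form \eqref{bounds} on the quasihyperbolic $r$-neighborhood of $Z$. Then this is also true on the orbit of that neighborhood. Let $P$ be the orbit of the closed $r/2$-neighborhood of $Z$.

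For $j$ in the next class and $h\ne1$, apply Lemma \ref{local} to $h$ and $P$, in coordinates where $B_j$ is the unit ball. We obtain maps $\varphi_{j,h}$ supported in $2B_j$. Put $\varphi=h\varphi_{j,h}h^{-1}$ on $h(2B_j)$, and let $\varphi$ be the identity elsewhere. The maps obtained by using finitely many $j$ are uniformly quasiconformal and converge to $\varphi$. So $\varphi$ is uniformly quasiconformal on all of $\R^3$.

The map $\varphi h\varphi^{-1}$ equals $h$ on $P$, and equals $h\varphi_{j,h}$ on $B_j$. Thus the inductive hypothesis holds with one more class, a smaller $r$ and larger constants.
\end{proof}

\section{The Knot Group}\label{group}

\begin{theorem}\label{cyclic}
For an admissible group, $\pi_1(M)$ is infinite cyclic.
\end{theorem}

We may assume \eqref{bounds}. In this section only, we invert in a point of $M$, so that $\Gamma$ is a Jordan curve in $\R^3$ and $M=S^3\setminus\Gamma$. M\"obius maps change quasihyperbolic metrics by a bounded factor \cite{GP}. So, near $\Gamma$, the action is still bi-Lipschitz and of bounded displacement in the quasihyperbolic metric. Let $g$ generate $G$. Then there is a constant $C$ such that, for $x\in M$ near $\Gamma$:\newline
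a. The singular values of $Dh(x)$, for $h\in G$, lie in $[1/C,C]$;\newline
b. The points $x$ and $gx$ are joined by a path of length at most $Cd(x)$ on which $d\ge d(x)/C$.

\begin{lemma}\label{disk}
Let $V\subset\R^3$ be a compact connected invariant smooth $3$-manifold with connected complement, and let $\Gamma\subset\Int V$. Let $c\subset\partial V$ be a smooth simple closed curve whose $m$ translates are pairwise disjoint. If $c$ is contractible in $V$, then it is contractible in $V\setminus\Gamma$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small. Constants in this proof may depend on $G$, $V$ and $c$, but not on $\delta$.

\emph{Step 1: random segments.} Triangulate the cubical grid of side $\delta$ in a standard way. Let $\Sigma$ be the frontier of the union of the cubes at distance at most $10\delta$ from $\Gamma$. It is a $2$-complex separating $\Gamma$ from $\partial V$, and $10\delta\le d\le12\delta$ on it.

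By property b, there are constants $n\ge2$ and $\tau>0$ such that each vertex $v$ of $\Sigma$ starts a chain $v=v_0,v_1,\dots,v_n=gv$ with $|v_i-v_{i+1}|\le\tau\delta$ and $d(v_i)\ge10\tau\delta$. For a small constant $\sigma$, replace all points $v_i$ with $i<n$, in all chains, by independent uniformly distributed points $x_i\in B(v_i,\sigma\delta)$. Replace $v_n$ by $x_n=gx_0$. Moving the vertices turns $\Sigma$ into an embedded complex $\Sigma'\subset V\setminus\Gamma$ which still separates $\Gamma$ from $\partial V$.

Let $e_1,e_2,\dots$ be the edges of $\Sigma'$ together with all segments $[x_i,x_{i+1}]$. Each $e_j$ lies in a nonrandom ball $B_j$ of radius comparable to $\delta$, with $2B_j$ at distance comparable to $\delta$ from $\Gamma$. The two ends of $e_j$ are independent, and by property a their densities are at most $C\delta^{-3}$. So the line through them has density at most $C\delta^{-2}$ with respect to the invariant measure on lines. Crofton's formula gives, for any surface $D$,
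\begin{equation}\label{crofton}
\operatorname{Prob}(e_j\cap D\ne\emptyset)\le C\delta^{-2}\area(D\cap B_j).
\end{equation}

\emph{Step 2: a family of metrics.} Let $0\le\chi^0_j\le1$ be a smooth function supported in $2B_j$ and equal to $1$ on $B_j$. Put $\chi_j=\sum_{h\in G}\chi_j^0\circ h$. By Theorem \ref{pardon}, there is a smooth action of $G$ on $S^3$ which agrees with the given one near $S^3\setminus\Int V$ and near the supports of all $\chi_j$. For the rest of the proof we use this action.

Average the Euclidean metric on $V$ over $G$, and modify it equivariantly near $\partial V$ to be a product there. Let $dA$ be its area element. On the supports of the $\chi_j$ it is comparable to the Euclidean one. For $\epsilon>0$ and a probability vector $w=(w_j)$, put
$$\area_w(D)=\int_D\Bigl(\epsilon+\sum_jw_j\chi_j\Bigr)dA.$$
This is the area in a smooth invariant metric. Let $\alpha(w)>0$ be the least area of a disk in $V$ bounded by $c$. We call the disks of this area \emph{$w$-minimizers}.

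Fix a smooth singular disk $\Delta$ in $V$ bounded by $c$, independent of $\delta$. For $y$ in a small fixed ball about the origin, let $\Delta_y=\Delta+\beta y$. Here $\beta$ is a cutoff function on the disk, equal to $1$ where $\Delta$ is near $\Gamma$ and to $0$ where $\Delta$ is near $\partial V$. By Fubini's theorem, the average over $y$ of $\int_{\Delta_y}\chi_j\,dA$ is at most $C\int_{\R^3}\chi_j\le C\delta^3$. Choose $\epsilon$ so that $\epsilon\int_{\Delta_y}dA\le\delta^3$ for all $y$. Then $\alpha(w)\le C\delta^3$ for all $w$.

\emph{Step 3: minimax.} Let $w$ maximize the continuous function $\alpha$. Let $w'$ be any probability vector, and let $D_s$ be a minimizer for $(1-s)w+sw'$, where $0<s<1$. Then
$$(1-s)\area_w(D_s)+s\area_{w'}(D_s)\le\alpha(w)\le\area_w(D_s).$$
Hence $\area_{w'}(D_s)\le\alpha(w)$, and $\area_w(D_s)\to\alpha(w)$ as $s\to0$. All our metrics are conformal to each other. Parametrize the disks $D_s$ conformally, with the three point normalization. As in the solution of the Plateau problem, a subsequence converges weakly in $W^{1,2}$ and uniformly on the boundary. By lower semicontinuity of the two energies, the limit is a $w$-minimizer $D$ with $\area_{w'}(D)\le\alpha(w)$.

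Thus for each $w'$ there is a $w$-minimizer $D$ with $\sum_jw'_j\int_D\chi_j\,dA\le\alpha(w)$. Consider the vectors $(\int_D\chi_j\,dA)_j$, where $D$ is a $w$-minimizer. By the separation theorem, their convex hull meets the set of vectors with all coordinates less than $2\alpha(w)$. So there are distinct $w$-minimizers $D_1,\dots,D_k$ and masses $\nu_i>0$ with sum $1$ such that
\begin{equation}\label{spread}
\sum_i\nu_i\sum_{h\in G}\int_{hD_i}\chi_j^0\,dA=\sum_i\nu_i\int_{D_i}\chi_j\,dA\le C\delta^3\quad\text{for all }j.
\end{equation}

Define the \emph{load} of $e_j$ to be the total mass of those $D_i$ which have a translate meeting $e_j$. By \eqref{crofton} and \eqref{spread}, its expectation is at most $C\delta$. So the probability that it is at least $1/(2n+2)$ is at most $C\delta$. Each load depends on two random points, and each random point affects a bounded number of loads. For small $\delta$, the Lov\'asz local lemma \cite{EL} gives a choice of the points for which all loads are less than $1/(2n+2)$. We fix this choice.

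\emph{Step 4: the median disk.} By Theorem \ref{my}, the disks $D_i$ are embedded and meet only along $c$. Number them in their order around $c$, starting from the complement of $V$. Then, for $i<l<i'$, the sphere $D_i\cup D_{i'}$ separates $\Int D_l$ from the connected set $S^3\setminus V$. Choose $l$ so that both $\sum_{i\le l}\nu_i$ and $\sum_{i\ge l}\nu_i$ are at least $1/2$.

Suppose that $D_l$ meets an edge $e$ of $\Sigma'$, and let $x_0$ be an end of $e$. The set
$$P=e\cup[x_0,x_1]\cup\dots\cup[x_{n-1},gx_0]\cup ge$$
is connected, and meets both $\Int D_l$ and $gD_l$. The disk $gD_l$ has least area for the curve $gc$, so it is disjoint from all $D_i$. Since it meets $\partial V$, it lies on the same side of each sphere $D_i\cup D_{i'}$ as $S^3\setminus V$. Therefore $P$ meets $D_i\cup D_{i'}$ whenever $i<l<i'$. So $P$ meets all $D_i$ with $i\le l$, or all $D_i$ with $i\ge l$. But the total mass of the disks meeting $P$ is at most the sum of $n+1$ loads, which is less than $1/2$. This is a contradiction.

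Thus $D_l$ misses the edges of $\Sigma'$. After a small perturbation, it meets $\Sigma'$ in finitely many circles, each inside a triangle. Replace the subdisks of $D_l$ bounded by the outermost circles with singular disks in these triangles. The result is a singular disk in $V\setminus\Gamma$ bounded by $c$.
\end{proof}

The next lemma is an equivariant form of an argument of McMillan \cite{Mc}.

\begin{lemma}\label{handlebody}
Every neighborhood of $\Gamma$ contains an invariant smooth handlebody $V$ such that $\Gamma\subset\Int V$ and $\partial V$ is incompressible in $V\setminus\Gamma$.
\end{lemma}

\begin{proof}
In the given neighborhood choose a compact connected invariant smooth neighborhood $V_0$ of $\Gamma$ with connected complement. It is irreducible. Since $\Gamma$ is a neighborhood retract, there is a smaller compact invariant smooth neighborhood $V_1\subset\Int V_0$ whose inclusion in $V_0$ is homotopic to a map into $\Gamma$. By Theorem \ref{pardon}, replace the action by a smooth one which agrees with it near $S^3\setminus\Int V_1$.

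Let $W\subset\Int V_0$ be a compact invariant $3$-manifold such that the fundamental group of each component of $\partial W$ has cyclic image in $\pi_1(V_0)$. We claim that $W$ lies in an invariant disjoint union of handlebodies in $\Int V_0$. We use induction on the sum of the squares of the genera of the components of $\partial W$.

If all components are spheres, take the outermost balls which they bound in $V_0$. Otherwise $\partial W$ is compressible in $V_0$, and Theorem \ref{my} gives a nonempty invariant family of disjoint compressing disks on one side of it. Let $W'$ be obtained from $W$ by these compressions. By induction, $W'$ lies in the interior of an invariant disjoint union of handlebodies $H'$.

If the disks are outside $W$, then $W\subset W'\subset H'$. If they are inside, then $W$ is $W'$ with $1$-handles attached along an invariant family of arcs. Moving $\partial H'$ in an invariant collar, we make it transverse to these arcs. The union of $H'$ with thin invariant tubes around the arcs is again a disjoint union of handlebodies. An equivariant ambient isotopy in $\Int V_0$ shrinks $W$ into this union. Applying the inverse isotopy proves the claim.

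Apply the claim to $V_1$, and take the handlebody containing $\Gamma$. It is invariant under the original action, because the two actions agree outside $V_1$. We return to the original action. If the boundary of the handlebody compresses inside it away from $\Gamma$, the loop theorem in the quotient gives an invariant family of disjoint compressing disks missing $\Gamma$. Cut along them, and keep the component containing $\Gamma$. This is an invariant handlebody of smaller genus, so the process stops.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cyclic}]
Since $H_1(M)=\Z$, it suffices to show that any compact set $X\subset M$ lies in a submanifold of $M$ with cyclic fundamental group. Take $V\subset\R^3\setminus X$ as in Lemma \ref{handlebody}. If $V$ is a ball, so is $S^3\setminus\Int V$.

Otherwise, smooth the action inside $V$ by Theorem \ref{pardon}, and apply Theorem \ref{my}. We obtain an invariant family of disjoint essential curves in $\partial V$ which normally generate the kernel of $\pi_1(\partial V)\to\pi_1(V)$. This homomorphism is onto a free group, so the curves cut $\partial V$ into planar pieces. By Lemma \ref{disk} and the incompressibility of $\partial V$ in $V\setminus\Gamma$, each curve has a nontrivial stabilizer. The stabilizer acts freely on the curve, so it preserves its direction and its two sides.

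Cap off a planar piece by disks. Its stabilizer acts on the resulting sphere as a cyclic group of rotations, and each cap contains a pole. So there are at most two caps. Hence all pieces are annuli, $V$ is a solid torus, and some $h\ne1$ preserves a meridian of $V$.

Since $\langle h\rangle$ acts freely on $\partial V$, there is an identification $V=D^2\times S^1$ in which $h|_{\partial V}$ rotates the first factor. Extend it over $V$ as a rotation of $D^2$. We obtain a smooth periodic map of $S^3$ fixing the core of $V$. By Theorem \ref{smith}, the core is unknotted. Thus $S^3\setminus\Int V$ is a solid torus in $M$ containing $X$.
\end{proof}

We now return to the coordinates of Definition \ref{admissible}.

\begin{corollary}\label{filling}
For every $a$ there is a uniform $b$ such that each loop in $A(z,a)$ with linking number $0$ is contractible in $A(z,b)$.
\end{corollary}

\begin{proof}
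We argue by contradiction, with a limit $(f_\infty,G_\infty)$ and a polyhedron $P$ as in the proof of Lemma \ref{limits}. The group $\pi_1(P)$ is finitely generated, so the kernel of the limiting linking number on it is normally generated by finitely many loops. By Theorem \ref{cyclic} for $G_\infty$, they are contractible in a compact subset $P'\supset P$ of $\R^3\setminus f_\infty(\R)$. For late terms of the sequence, the linking number on $\pi_1(P)$ equals the limiting one, and $P'$ lies in the rescaled set $A(z,b)$ for a fixed $b$. This is a contradiction.
\end{proof}

\section{Conjugacy}\label{conjugacy}

\begin{theorem}[Quasiconformal Smith Conjecture]\label{main}
Let $g$ be an orientation preserving periodic quasiconformal homeomorphism of $S^3$ with a fixed point. Then there is a quasiconformal homeomorphism $F$ of $S^3$ such that $F^{-1}gF$ is a rotation. The dilatation of $F$ depends only on the period and the dilatation of $g$.
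\end{theorem}

We may assume that $g$ generates an admissible group $G$ satisfying \eqref{bounds}. Let $N=M/G$. The manifold $M$ is irreducible by Alexander's theorem. So $N$ is orientable, irreducible and, being noncompact, aspherical. Its fundamental group is torsion free and contains $\Z$ with finite index. Hence there is an isomorphism $\lambda:\pi_1(N)\to\Z$. A loop with $\lambda=\pm1$ will be called a \emph{generator}. Since $H_2(N;\Z_2)=0$, every closed connected surface in $N$ bounds a unique compact region, its \emph{inside}.

Replace $d$ by a regularized distance function in the quasihyperbolic metric, and average over $G$. By \eqref{bounds} and Lemma \ref{limits}, this gives a complete metric on $N$ with bounded geometry, whose lift is comparable to the quasihyperbolic metric. So $N$ has a triangulation of bounded valence whose simplices are uniformly bi-Lipschitz to a standard one \cite{At,Bo}. All surfaces and embeddings below are piecewise linear.

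Define $p:N\to\HH$ on each vertex as $z(x)$ for some lift $x$, and extend it affinely in the coordinates $(s,t)$. Write $N(Y)=p^{-1}(Y)$, and $N(z,R)=N(\{z\}^R)$. By Remark \ref{compare} and Lemma \ref{limits}, for every $x\in M$ the value of $p$ at the image of $x$ is at bounded distance from $z(x)$. So $p$ is proper, and the images of simplices have bounded diameter. The number of simplices meeting $N(z,R)$ is bounded in terms of $R$.

\begin{lemma}\label{lifting}
There is a uniform $R$ such that:\newline
$1)$ Each set $N(z,R)$ contains a generator;\newline
$2)$ For a path $\alpha$ in $\HH$ from $p(x)$ to $p(y)$, there is a path from $x$ to $y$ in $N(\alpha^R)$ whose projection is homotopic to $\alpha$ in $\alpha^R$ with fixed ends;\newline
$3)$ If $\gamma$ is a loop with $\lambda(\gamma)=0$ and $p\gamma$ is contractible in $Y\subset\HH$, then $\gamma$ is contractible in $N(Y^R)$.
\end{lemma}

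\begin{proof}
By Remark \ref{compare}, Lemma \ref{limits} and Corollary \ref{filling}, for each $r$ there is $r'$ such that any two points of $N(z,r)$ are joined in $N(z,r')$, and any loop in $N(z,r)$ with $\lambda=0$ is contractible in $N(z,r')$.

$1)$ The group $\pi_1(N)$ is generated by the images of a loop at $x\in M$ with linking number $1$ and of a path from $x$ to $gx$. By Lemma \ref{limits}, both can be chosen in $A(z,b)$ with $b$ bounded.

$2)$ Divide $\alpha$ into pieces of diameter less than $1$. By $1)$, there are points of $N$ projecting within bounded distance of the division points. Join consecutive ones by paths with bounded projections. The homotopy exists because hyperbolic balls are convex.

$3)$ Triangulate a null-homotopy of $p\gamma$ so that the images of the triangles have diameter less than $1$. Lift its interior vertices and edges as in $2)$. The values of $\lambda$ on the boundaries of the triangles have sum zero. Inserting powers of local generators into the interior edges, along a spanning tree of the dual graph, we make all these values zero. Now each triangle can be filled with bounded projection.
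\end{proof}

We fix such an $R$, larger than three times the diameter of the image of any simplex. A \emph{rectangle} is a product of two compact intervals in the coordinates $(s,t)$.

\begin{lemma}\label{inside}
Let $V$ be the inside of a closed connected surface $T\subset N$.\newline
$1)$ If $T\subset N(Q^r)$ for a rectangle $Q$, then $V\subset N(Q^{r+R})$.\newline
$2)$ If $V$ contains a generator, then $T$ is not a sphere. If in addition $T$ is a torus, then $V$ is a solid torus and $\lambda:\pi_1(V)\to\Z$ is an isomorphism.
\end{lemma}

\begin{proof}
$1)$ Let $p(x)\notin Q^{r+R}$. One of the two horizontal rays from $p(x)$ misses $Q^{r+R}$. Lifting a long part of it by Lemma \ref{lifting}, we join $x$ to a point outside the compact set $V$ without meeting $T$.

$2)$ A sphere bounds a ball, which contains no generator. A torus is compressible, since $\pi_1(N)=\Z$. If a compressing disk were outside $V$, then $V$ would lie inside a sphere. So the disk is in $V$, and cutting along it gives a ball. Thus $V$ is a solid torus, and $\lambda$ maps $\pi_1(V)=\Z$ onto $\Z$.
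\end{proof}

To keep the constants uniform we use the familiar finiteness device of piecewise linear approximation (compare \cite{Va2}).

\begin{definition}\label{finite}
A \emph{pattern} is a finite subcomplex of $N$, together with a finite list of subpolyhedra and of piecewise linear maps into it from fixed compact polyhedra. A family of patterns has \emph{finite type} if it has finitely many classes under simplicial isomorphism.

Subcomplexes with a bounded number of simplices form a family of finite type. We adopt the following rule. Suppose that an object is known to exist in such a subcomplex, with properties expressed in terms of a pattern constructed earlier. Then we choose it once for each isomorphism class, independently of $G$, and transport it by isomorphisms. A bounded number of rounds of such choices produces families of finite type.
\end{definition}

For a loop $\gamma$ in $N\setminus p^{-1}(z)$, let $w_z(\gamma)$ be the winding number of $p\gamma$ about $z$.

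\begin{lemma}\label{rectangle}
Let $Q$ be a rectangle, and let $J\subset Q$ be a nonempty connected set with $\dist(J,\partial Q)>10R$. There is a solid torus $V\subset N$ such that:\newline
$1)$ $N(J^R)\subset\Int V$, $\ V\subset N(Q^{4R})$ and $\partial V\subset N((\partial Q)^{3R})$;\newline
$2)$ The maps $\lambda:\pi_1(V)\to\Z$ and $(w_z,\lambda):\pi_1(\partial V)\to\Z^2$, for $z\in J$, are isomorphisms.\newline
For rectangles of bounded diameter, these solid tori form a family of finite type.
\end{lemma}

\begin{proof}
Let $Y$ be the open annulus $Q^R\setminus Q$. Let $S$ be the boundary of the second derived neighborhood of the union of the simplices meeting $N(Q)$. Then $S\subset N(Y)$. Let $W$ be the interior of the union of the simplices meeting $N(Y^R)$. Then $W\subset N((\partial Q)^{3R})$. Compress $S$ in $W$ as long as possible, following the rule of Definition \ref{finite}. Each component of the resulting surface $S'$ is $\pi_1$-injective in $W$, and is obtained from a subsurface of $S$ by attaching disks.

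By Lemma \ref{lifting}, the set $N(J^R)$ lies in one component of $N\setminus W$ and contains a generator. The surfaces $S$ and $S'$ are homologous in $W$. So $N(J^R)$ is inside an odd number of components of $S'$. Let $T$ be one of them, and let $V$ be its inside. By Lemma \ref{inside}, statement $1)$ holds and $T$ is not a sphere.

Let $\gamma$ be a loop in $T$ with $w_z(\gamma)=\lambda(\gamma)=0$. Move it into $T\cap S$. Then $p\gamma$ is contractible in $Y$. By Lemma \ref{lifting}, $\gamma$ is contractible in $W$, and hence in $T$. So $(w_z,\lambda)$ is injective on $\pi_1(T)$, and $T$ is a torus. By Lemma \ref{inside}, $V$ is a solid torus and $\lambda$ is an isomorphism on $\pi_1(V)$.

It remains to show that $w_z(\mu)=\pm1$ for a meridian $\mu$ of $V$. Lift a large circle about $z$, and insert a power of a local generator. This gives a loop $\gamma$ outside $V$ with $w_z(\gamma)=1$ and $\lambda(\gamma)=0$. It bounds in $N$, and $H_2(N,N\setminus\Int V)$ is generated by a meridian disk. So $\gamma$ is homologous in $N\setminus\Int V$ to a multiple of $\mu$. Thus $w_z(\mu)$ divides $1$.
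\end{proof}

\begin{definition}\label{wall}
Let $a$ be a large integer, and $\ell=a^9$. The \emph{bricks}
$$[k\ell^{j+3},(k+1)\ell^{j+3}]\times[\ell^j,\ell^{j+1}],\qquad j,k\in\Z,$$
tile $\HH$ and are isometric to each other. The union of their boundaries is a graph $E$ whose vertices are the corners. The top of a brick $b$ is one edge. Its bottom consists of the tops of $\ell$ bricks, the \emph{children} of $b$, which we order from left to right.

For a vertex $v=(s,t)$ put $Q_v=[s-a^4t,s+a^4t]\times[t/a^4,a^4t]$. For a horizontal edge $e=[s,s']\times\{t\}$ put
$$Q_e=[s+a^2t,s'-a^2t]\times[t/a,at],\qquad J_e=[s+a^3t,s'-a^3t]\times\{t\}.$$
For a vertical edge $e=\{s\}\times[t,t']$ put
$$Q_e=[s-t',s+t']\times[a^2t,t'/a^2],\qquad J_e=\{s\}\times[a^3t,t'/a^3].$$
For an end $v$ of $e$, let $z_{v,e}$ be the end of $J_e$ nearest to $v$. Let $J_v$ be the union of the segments $[v,z_{v,e}]$.
\end{definition}

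\begin{remark}\label{distances}
The distance between $(s,t)$ and $(s',t')$ is at least $|\log(t/t')|$, and at least $\operatorname{arsinh}(|s-s'|/\min(t,t'))$. So we can fix $a$ for which all the following distances exceed $10R$:\newline
a. Between distinct rectangles $Q_v$, and between distinct rectangles $Q_e$;\newline
b. Between $Q_v$ and $Q_e$ when $v\notin e$, and between $v$ and $Q_e$ when $v\in e$;\newline
c. From $J_v$ to $\partial Q_v$, and from $J_e$ to $\partial Q_e$.
\end{remark}

A map from a subset of $\HH\times S^1$ to $N$ is \emph{controlled} if its composition with $p$ is at bounded distance from the projection to $\HH$. Here $S^1=\R/\Z$.

\begin{lemma}\label{skeleton}
There is a controlled embedding $\Phi:E\times S^1\to N$ which sends each circle $\{z\}\times S^1$ to a loop with $\lambda=1$. Its restrictions to the sets $\partial b\times S^1$ have finite type, the bricks being identified by affine isometries of $\HH$.
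\end{lemma}

\begin{proof}
Apply Lemma \ref{rectangle} to all pairs $(Q_v,J_v)$ and $(Q_e,J_e)$. We obtain solid tori $V_v$ and $V_e$ with boundaries $T_v$ and $T_e$. By Remark \ref{distances}, the $V_v$ are pairwise disjoint, the $V_e$ are pairwise disjoint, and $V_e$ meets $V_v$ only if $v\in e$.

All modifications below take place in thin collars of the tori $T_v$, contained in $N((\partial Q_v)^{4R})$. These collars are disjoint. They miss all the sets $N(v,R)$ and $N(z_{v,e},R)$. First we make the tori $T_e$ transverse to the tori $T_v$ by isotopies in the collars.

Let $e$ have ends $v$ and $v'$, and let $c$ be a circle of $T_e\cap T_v$. If $c$ bounds a disk in $T_v$, then $\lambda(c)=0$ and $c$ has winding number $0$ about $z_{v',e}$. By Lemma \ref{rectangle}, it bounds a disk in $T_e$. Suppose instead that $c$ is essential in $T_v$. We have $w_v(c)=0$, because the original torus $T_e$ projects into the disk $Q_e^{4R}$, which misses $v$. The class of $c$ in $\pi_1(T_v)$ is primitive, so Lemma \ref{rectangle} gives $\lambda(c)=\pm1$.

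Remove the circles of the first kind by surgery on the tori $T_e$ along disks in $T_v$, innermost first. The surfaces remain disjoint, and $T_e$ becomes a torus $T'_e$ together with some spheres. The remaining circles are generators, so they are essential curves in $T'_e$.

Consider generators in $N(z_{v,e},R)$ and in $N(v,R)$. The first is inside $T_e$, and the second is outside. Neither is inside a sphere. The new surface is homologous to $T_e$ by a chain in the collars, so the first generator is inside $T'_e$ and the second is outside. Both lie in $\Int V_v$, so $T'_e$ meets $V_v$. In the same way it meets $V_{v'}$. Hence it meets both $T_v$ and $T_{v'}$.

The remaining circles cut $T'_e$ into annuli. One of them, $A_e$, has one boundary circle in $T_v$ and the other in $T_{v'}$. The annuli $A_e$ are disjoint, and their interiors miss the solid tori of all vertices.

Let $\Phi$ map the product of the middle third of $e$ with $S^1$ homeomorphically onto $A_e$, with $\lambda=1$ on the circles. The boundary circles on $T_v$ are disjoint, coherently oriented longitudes of $V_v$. So there is a product structure $V_v=D^2\times S^1$ in which they are the circles $\{y\}\times S^1$, with their given parametrizations. Coning the points $y$ to the center of $D^2$, we extend $\Phi$ over the remaining star of $v$.

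The map $\Phi$ is controlled by Lemma \ref{rectangle}. There were four rounds of local choices: solid tori, modifications in the collars, parametrized annuli, and stars. The rule of Definition \ref{finite} gives finite type.
\end{proof}

\begin{proposition}\label{product}
There is a controlled, uniformly bi-Lipschitz homeomorphism $\Phi:\HH\times S^1\to N$.
\end{proposition}

\begin{proof}
Take $\Phi$ from Lemma \ref{skeleton}. For a brick $b$, let $V_b$ be the inside of the torus $\Phi(\partial b\times S^1)$. By Lemma \ref{inside}, it is a solid torus lying over a bounded neighborhood of $b$, and $\lambda$ is an isomorphism on $\pi_1(V_b)$.

Every component of $E\setminus\partial b$ is unbounded. Since $\Phi$ is controlled, $\Phi((E\setminus\partial b)\times S^1)$ misses $V_b$. So the sets $\Int V_b$ are components of $N\setminus\Phi(E\times S^1)$. They have distinct frontiers, so they are disjoint.

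Let $n_b=\lambda(\Phi(\partial b\times\{0\}))$, with $\partial b$ oriented counterclockwise. This integer is determined by the pattern formed by $V_b$ and $\Phi|_{\partial b\times S^1}$. Hence it is bounded. We remove it by bounded twists, which is possible because $\HH$ is not amenable (compare \cite{BW}). We need bounded integers $k_b$ such that
\begin{equation}\label{flow}
n_b-k_b+\sum_{b'\text{ a child of }b}k_{b'}=0\quad\text{for every }b.
\end{equation}
If $b'$ is the second child of $b$, put $k_{b'}=-n_b$. If it is a later child, put $k_{b'}=0$. To a first child assign the value of its nearest ancestor which is not a first child, or $0$ if there is none. Then each first child has the value of its parent, and \eqref{flow} holds.

Parametrize the top edge of $b$ from left to right by $u\in[0,1]$. Over this edge, precompose $\Phi$ with $(u,\theta)\mapsto(u,\theta+k_bu)$. This preserves finite type. By \eqref{flow}, each loop $\Phi(\partial b\times\{0\})$ now has $\lambda=0$, so it is a meridian of $V_b$. Thus $\Phi$ extends to homeomorphisms $b\times S^1\to V_b$, which we choose of finite type.

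The resulting map $\HH\times S^1\to N$ is continuous and injective. It is controlled, hence proper. By invariance of domain, it is a homeomorphism. Over the bricks it has finitely many piecewise linear models, so it changes the lengths of paths by a bounded factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(s,t,\theta)$ be cylindrical coordinates about a line $\R\subset\R^3$. The quasihyperbolic metric of $\R^3\setminus\R$ is $(ds^2+dt^2)/t^2+d\theta^2$. Its quotient by the group of rotations of order $m$ about $\R$ is $\HH\times S^1$, up to the length of the circle. The homeomorphism of Proposition \ref{product} lifts to the $m$-fold covers. We obtain a homeomorphism $F:\R^3\setminus\R\to M$ which conjugates the group of rotations to $G$. It is uniformly bi-Lipschitz in the quasihyperbolic metrics, and so it is uniformly quasiconformal.

Since $\Phi$ is controlled, Remark \ref{compare} gives a uniform $a_0$ such that
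\begin{equation}\label{position}
F(s,t,\theta)\in A((s,t),a_0).
\end{equation}
Hence setting $F=f$ on $\R$ gives a continuous bijection of $\R^3$, which is a homeomorphism by invariance of domain. A line is removable for quasiconformal homeomorphisms \cite[Theorem 35.1]{Va}. So $F$ is uniformly quasiconformal on $\R^3$, and on $S^3$. Composing it with the conjugacy of Proposition \ref{normal} completes the proof.
\end{proof}

\begin{theorem}\label{lip}
Let $g\ne\mathrm{id}$ be an orientation preserving periodic bi-Lipschitz homeomorphism of $\R^3$. Then $g$ is conjugate to a rotation by a bi-Lipschitz homeomorphism if and only if its fixed set is a chord-arc curve.
\end{theorem}

\begin{proof}
The condition is clearly necessary. If it holds, take $f$ bi-Lipschitz, and let the constants depend on $f$ and $g$. The bi-Lipschitz case of Theorem \ref{sullivan} makes the homeomorphisms in Lemma \ref{local} and Proposition \ref{normal} bi-Lipschitz.

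Now $\rho(s,t)$ is comparable to $t$. By \eqref{position}, so is $d(F(s,t,\theta))$. Hence $F$ is locally bi-Lipschitz on $\R^3\setminus\R$ in the Euclidean metric, with one constant. It is also bi-Lipschitz on $\R$. Splitting any segment at its first and last points on $\R$, we see that $F$ is Lipschitz. The same argument with $\Gamma$ in place of $\R$ applies to $F^{-1}$.
\end{proof}

\end{document}
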